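\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}
\newcommand{\arxiv}[1]{\href{http://arxiv.org/abs/#1}{\texttt{arXiv:#1}}}
\setlist{topsep=2pt,itemsep=0pt}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\sE}{\mathscr{E}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Nb}{\textup N}
\newcommand{\es}{\emptyset}
\newcommand{\sm}{\setminus}
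\newcommand{\nind}{\textup{\textsf{\#ind}}}

\title{Counting Independent Sets without Long Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a deterministic polynomial time algorithm which counts exactly the weighted independent sets of any graph with no induced cycle of length five or more. Dyer and M\"uller asked whether this is possible for the perfect graphs in this class. The same algorithm applies to all graphs with no induced path on five vertices. For both classes, the known polynomial time algorithms only find a maximum weight independent set, and the known counting methods take quasipolynomial time.

The algorithm is based on least squares. We show that nearly all terms cancel in a natural inclusion--exclusion formula for breaking the graph into smaller pieces. The surviving terms lie in a space of polynomial dimension, so the count can be recovered by solving linear equations whose coefficients are counts for the pieces.
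\end{abstract}

\section{Introduction}\label{sec:intro}

Counting independent sets is \#P-complete even in bipartite graphs~\cite{ProBal}, where approximate counting is the unresolved problem \#BIS~\cite{DyGoGJ}. So perfection, which makes a maximum independent set easy to find, is not enough for counting. Dyer and M\"uller~\cite{Thick} gave an exact counting algorithm for \emph{quasi thick forests}, a class which contains the chordal graphs. These graphs are perfect and have no \emph{long hole}, that is, no induced cycle of length at least five. They asked~\cite[Sec.\,3.1]{Thick} whether independent sets can be counted in polynomial time throughout the class $\sP_0$ of perfect graphs without long holes.

We show that they can, and that perfection is not needed. Our main result, Theorem~\ref{thm:main} in section~\ref{sec:counting}, is a deterministic polynomial time algorithm for exactly counting weighted independent sets in a class $\sE$ which contains \emph{all graphs without long holes} and \emph{all $P_5$-free graphs}. It follows that we can compute the whole independence polynomial of such a graph, and sample exactly from the hard-core distribution at any fugacities.

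A maximum weight independent set in these graphs can be found in polynomial time~\cite{ACPRS,LVV}, by dynamic programming over many tree decompositions at once. An independent set may be compatible with any number of the decompositions. This does no harm when taking a maximum, but it ruins a sum. The usual remedy is to delete each vertex after it has been considered, but then there is no evident polynomial bound on the number of subgraphs which arise.

We correct the overcounting by linear algebra instead. Regard each vertex set $U$ as a function on independent sets, indicating whether they are contained in $U$. If the function of the whole vertex set lies in the span of those of $U_1,\ldots,U_N$, then the count for the graph is determined by the counts for the sets $U_i\cap U_j$. We need not know the coefficients of the linear relation in advance, only that it exists. This is explained in section~\ref{sec:IE}.

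The work lies in finding suitable sets $U_i$. In section~\ref{sec:separators} we study the separators of a graph in $\sE$. There may be exponentially many, but we show that the functions they define span a space of polynomial dimension. In section~\ref{sec:shatter} we apply inclusion--exclusion to all ways of breaking the graph into small pieces. The formula has exponentially many terms, but we prove that a term vanishes unless it deletes a union of at most five separators. This is the central step. In section~\ref{sec:counting} we combine these facts into an algorithm.

The degree of our polynomial time bound is very large, and we have not tried to reduce it. Nor do we resolve the problem for graphs which may have holes of length six.

\subsection{Previous work}\label{sec:previous}

Exact counting in polynomial time was known for several classes without long holes. These include chordal graphs, by Okamoto, Uno and Uehara~\cite{OUU}, and cocomparability graphs and quasi thick forests, by Dyer and M\"uller~\cite{Cocomp,Thick}. For chordal bipartite graphs it can be deduced from the algorithm of Brault-Baron, Capelli and Mengel~\cite{BCM} for $\beta$-acyclic constraint problems. The algorithm in~\cite{Thick} uses clique cutsets, following~\cite{DJMV}, and so gives nothing for graphs in $\sP_0$ which have no clique cutset and are not cobipartite.

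For the optimisation problem, Lokshtanov, Vatshelle and Villanger~\cite{LVV} gave a polynomial time algorithm in $P_5$-free graphs, using the \emph{potential maximal cliques} of Bouchitt\'e and Todinca~\cite{BT1,BT2}. Chudnovsky, Pilipczuk, Pilipczuk and Thomass\'e~\cite{CPPT} studied these in graphs without long holes. Abrishami, Chudnovsky, Pilipczuk, Rz\k{a}\.zewski and Seymour~\cite{ACPRS} then introduced the class which we call $\sE$, and solved the optimisation problem there by means of \emph{containers} for separators. Section~\ref{sec:separators} owes much to~\cite{ACPRS,BT2,CPPT}, as we indicate in place. We need exact descriptions of separators rather than containers, so we give full proofs.

There are quasipolynomial branching algorithms for graphs without long induced paths~\cite{GarLok,PPR} or cycles~\cite{GLPPR}. Branching algorithms of this kind adapt to counting, as noted in~\cite{ALLRSS} for the case of paths. Their time bounds, $n^{O(\log^2n)}$ for $P_5$-free graphs and $n^{O(\log^3n)}$ for graphs without long holes, are the best previous bounds for our problem that we know of.

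The least squares step is the case of equality in the lower bound of Gallot~\cite{Gallot} and Kounias~\cite{Kounias} for the probability of a union. Our cancellation argument is related to Barmak's star clusters~\cite{Barmak}, and our big sets form a bramble in the sense of Seymour and Thomas~\cite{SeyTho}.

\subsection{Preliminaries}\label{sec:prelims}

Throughout, $G=(V,E)$ is a finite simple graph with $V=\{v_1,\ldots,v_n\}$. For $U\subseteq V$, we write $\Nb(U)$ for the set of vertices outside $U$ with a neighbour in $U$, and $\Nb[U]=\Nb(U)\cup U$. We say that $U$ is \emph{adjacent} to $u$ if $u\in\Nb(U)$. We abbreviate $U\cup\{u\}$ to $U+u$ and $U\sm\{u\}$ to $U-u$.

A set $U$ is \emph{connected} if it is nonempty and $G[U]$ is connected. The \emph{components} of $U$ are the vertex sets of the components of $G[U]$. Two sets \emph{touch} if they intersect or are joined by an edge, and otherwise they are \emph{anticomplete}.

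Each vertex $v$ has a rational weight $w(v)$, of either sign. Let
\[ W(U)=\sum_{J\subseteq U}\ \prod_{v\in J}w(v), \]
where $J$ ranges over independent sets, and let $\nind(U)$ be the number of independent subsets of $U$. Both quantities are products over the components of $U$. To \emph{evaluate} $U$ means to compute both of them.

We write $[U]$ for the function on the independent sets $J$ of $G$ which is $1$ if $J\subseteq U$ and $0$ otherwise. Thus $[U][U']=[U\cap U']$. An identity $[K]=\sum_ic_i[U_i]$ implies $W(K)=\sum_ic_iW(U_i)$ for every choice of weights.

\subsubsection{Graph classes}

A \emph{hole} is an induced cycle of length at least four. An \emph{extended $C_5$} is a hole of length five together with a sixth vertex, adjacent to exactly one vertex of the hole or to exactly two consecutive vertices. Following~\cite{ACPRS}, let $\sE$ be the class of graphs with no hole of length at least six and no induced extended $C_5$. Let $\sH$ be the class of graphs without long holes, and $\sQ$ that of quasi thick forests. Then
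\[ \text{chordal}\ \subset\ \sQ\ \subset\ \sP_0\ \subset\ \sH\ \subset\ \sE,\qquad\qquad P_5\text{-free}\ \subset\ \sE. \]
The first two inclusions are in~\cite{Thick}. The last holds because each graph excluded from $\sE$ contains an induced $P_5$, the path on five vertices.

\subsubsection{Separators and potential maximal cliques}

A component $D$ of $G-S$ is \emph{full} if $\Nb(D)=S$, and $S$ is a \emph{minimal separator} if it has at least two full components. Let $T$ be connected and let $L$ be a component of $G-\Nb[T]$. We write $T^L$ for the component of $G-\Nb(L)$ which contains $T$. Since $\Nb(L)\subseteq\Nb(T)$, the set $\Nb(L)$ is a minimal separator, with distinct full components $L$ and $T^L$.

The \emph{adhesions} of a set $\Omega\subseteq V$ are the sets $\Nb(D)$, for $D$ a component of $G-\Omega$. We call $\Omega$ a \emph{potential maximal clique} (PMC) if it has no full component, and any two nonadjacent vertices of $\Omega$ lie in a common adhesion. This is the characterisation given in~\cite{BT1}, which we take as the definition. Each adhesion $\Nb(D)$ of a PMC is a minimal separator, because any vertex of $\Omega\sm\Nb(D)$ lies in a second full component.

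\section{Inclusion--exclusion}\label{sec:IE}

\subsection{Least squares}

The following lemma turns the existence of a linear relation into an algorithm.

\begin{lem}\label{lem:squares}
Let $U_1,\ldots,U_N\subseteq K$, and suppose that $[K]$ lies in the rational span of $[U_1],\ldots,[U_N]$. Then the equations
\begin{equation}\label{eq:normal}
 \sum_{j=1}^N\nind(U_i\cap U_j)\,c_j=\nind(U_i)\qquad(1\le i\le N)
\end{equation}
have a rational solution, and every solution satisfies $[K]=\sum_jc_j[U_j]$.
\end{lem}
\begin{proof}
Use the inner product $\langle f,g\rangle=\sum_Jf(J)g(J)$, summed over independent sets. Then \eqref{eq:normal} says that $f=[K]-\sum_jc_j[U_j]$ is orthogonal to every $[U_i]$. Since $f$ lies in their span, this holds if and only if $f=0$.
\end{proof}

\subsection{M\"obius coefficients}\label{sec:mobius}

Consider any family of subsets of $V$, called \emph{faces}, such that every subset of a face is a face. For disjoint $Q,R\subseteq V$ put
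\[ \mu(Q;R)=\sum_{Y\subseteq R:\ Q\cup Y\text{ is a face}}(-1)^{|Y|},\qquad\qquad \mu(Q)=\mu(Q;V\sm Q). \]
Exchanging the order of summation gives, for any $J\subseteq V$,
\begin{equation}\label{eq:mobius}
 \sum_{Q\supseteq J}\mu(Q)=\sum_{\text{faces }U\supseteq J}\ \sum_{J\subseteq Q\subseteq U}(-1)^{|U\sm Q|}
 =\begin{cases}1&\text{if $J$ is a face,}\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lem}\label{lem:mobius}
Suppose that $\mu(Q;R)\ne0$. Then $Q$ is a face, and
\begin{enumerate}[label=(\alph*)]
\item for each $u\in R$ there is a face $U$ with $Q\subseteq U\subseteq Q\cup R$ such that $U+u$ is not a face;\label{mob:cone}
\item for each $M\subseteq V$ there is a set $Y\subseteq R\sm M$ with $\mu(Q\cup Y;R\cap M)\neq0$.\label{mob:step}
\end{enumerate}
\end{lem}
\begin{proof}
If $Q$ is not a face, the sum defining $\mu(Q;R)$ is empty. If \ref{mob:cone} fails for $u$, the terms for $Y$ and $Y+u$ cancel in pairs. Part~\ref{mob:step} follows from
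$\mu(Q;R)=\sum_{Y\subseteq R\sm M}(-1)^{|Y|}\mu(Q\cup Y;R\cap M)$.
\end{proof}

To illustrate the method, we give a simple application, which is not needed later. The cancellation here can also be read off from~\cite[Lem.\,3.2]{Barmak}.

\begin{prop}\label{prop:few}
If a graph has $N$ maximal independent sets, then $W(V)$ can be computed in time polynomial in $N$ and the size of the input.
\end{prop}
\begin{proof}
Let the faces be the independent sets, so that $[V]=\sum_Q\mu(Q)[Q]$ by~\eqref{eq:mobius}. Suppose $\mu(Q)\neq0$, and let $M_1\supseteq Q$ be a maximal independent set. By Lemma~\ref{lem:mobius}\ref{mob:step}, we have $\mu(Q\cup Y;M_1\sm Q)\ne0$ for some $Y\subseteq V\sm M_1$. By part~\ref{mob:cone}, every vertex of $M_1\sm Q$ has a neighbour in $Y$. Hence $Q=M_1\cap M_2$ for any maximal independent set $M_2\supseteq Q\cup Y$. So we list the maximal independent sets~\cite{TIAS} and apply Lemma~\ref{lem:squares} to their pairwise intersections. All the sets which must be evaluated are edgeless.
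\end{proof}

We will follow the same plan in $\sE$, but with faces whose components are merely smaller than $G$. We must then also ensure that only polynomially many components need to be evaluated.

\section{Separators}\label{sec:separators}

From now on we assume that $G\in\sE$.

\subsection{Nested neighbourhoods}

The two lemmas in this section are general forms of arguments in~\cite[Sec.\,3]{ACPRS}.

\begin{lem}\label{lem:nested}
Let $B,P,P'$ be connected sets such that $P\cap P'\neq\es$ and $B$ is anticomplete to $P\cup P'$. Then there are no nonadjacent $x,x'\in\Nb(B)$ such that $x$ touches $P$ but not $P'$, and $x'$ touches $P'$ but not $P$.
\end{lem}
\begin{proof}
Suppose that $x,x'$ exist, and note that they lie outside $P\cup P'$. A vertex $p\in P\cap P'$ is adjacent to neither. Let $P_0$ be the component of $(P\cup P')\sm\Nb(\{x,x'\})$ containing $p$. Follow a path in $P$ from $p$ until it first reaches a neighbour $y$ of $x$. No vertex of $P$ is adjacent to $x'$, so $y\in\Nb(P_0)$ and $yx'\notin E$. Similarly there is $y'\in P'\cap\Nb(P_0)$ which is adjacent to $x'$ but not to $x$.

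Let $\pi$ be a shortest path from $x$ to $x'$ with interior in $B$. If $yy'\notin E$, then $\pi$ and a shortest path from $y$ to $y'$ with interior in $P_0$ form a hole of length at least six. If $yy'\in E$, then $\pi$, $y$ and $y'$ form a long hole, which must have length five. A neighbour of $y$ in $P_0$ then gives an extended $C_5$.
\end{proof}

\begin{lem}\label{lem:clique}
Given a family of pairwise touching connected sets, let $Z$ be a minimal connected set which touches all of them. If $|Z|\geq4$, then $Z$ is a clique.
\end{lem}
\begin{proof}
Call $z\in Z$ \emph{removable} if $Z-z$ is connected. Then some member $L_z$ of the family is anticomplete to $Z-z$, and so $z\in\Nb(L_z)$. Suppose that $Z$ is not a clique. Two vertices $z,z'$ at maximum distance in $G[Z]$ are nonadjacent and removable. Let $\pi$ be a shortest path between them in $G[Z]$, with interior $B$.

Suppose first that $\pi$ contains all of $Z$. The connected set $L_z\cup L_{z'}$ is anticomplete to $B$ and contains no common neighbour of $z$ and $z'$. So a shortest path through it completes $\pi$ to a hole of length at least six. Otherwise, extend $\pi$ to a spanning tree of $G[Z]$. This has a leaf $z''$ outside $\pi$, which is removable. Now Lemma~\ref{lem:nested} is contradicted by $x=z$, $x'=z'$, $P=L_z\cup L_{z''}$ and $P'=L_{z'}\cup L_{z''}$.
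\end{proof}

\subsection{Minimal separators}

Two $k$-cliques joined by a perfect matching form a graph in $\sE$ with $2^k-2$ minimal separators. So we cannot list them. We will describe them in such a way that only a bounded number of the vertices of any independent set matter.

A \emph{frame} is a triple $\phi=(B,C,p)$, where $p\in V\sm\Nb[B]$ and either
\begin{enumerate}[label=(\roman*)]
\item $B$ is a connected set of at most three vertices and $C=\Nb(B)$, or
\item $B=\{b_1\}$ and $C=(\Nb(b_1)\cap\Nb(b_2))\sm\Nb[\{a_1,a_2\}]$ for some vertices $a_1,a_2,b_1,b_2$.
\end{enumerate}
There are $O(n^5)$ frames, and always $C\subseteq\Nb(B)$. A \emph{$\phi$-fringe} is either $\es$ or a set $C\cap\Nb(P)$, where $P$ is connected, contains $p$ and is anticomplete to $B$. A \emph{fringe} is a $\phi$-fringe for some~$\phi$.

\begin{lem}\label{lem:fringe}
Let $\phi=(B,C,p)$ be a frame.
\begin{enumerate}[label=(\alph*)]
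\item The union of two $\phi$-fringes is a $\phi$-fringe. For any $U\subseteq V$, the largest $\phi$-fringe disjoint from $U$, denoted by $\phi(U)$, can be found in polynomial time.\label{fr:union}
\item Each independent set $J$ has a subset $J_\phi$ with $|J_\phi|\le1$ such that a $\phi$-fringe meets $J$ if and only if it meets $J_\phi$.\label{fr:top}
\end{enumerate}
\end{lem}
\begin{proof}
The union of the fringes given by $P$ and $P'$ is given by $P\cup P'$. The fringe given by $P$ avoids $U$ exactly when $P$ is anticomplete to $U\cap C$. So $\phi(U)$ is given by the component of $G-\Nb[B\cup(U\cap C)]$ containing $p$, and is empty if there is no such component. This proves~\ref{fr:union}.

By Lemma~\ref{lem:nested}, the intersections of $J$ with the $\phi$-fringes form a chain under inclusion. Let $J_\phi$ consist of one vertex from the least nonempty member of the chain, if there is one, and otherwise let $J_\phi=\es$. This proves~\ref{fr:top}.
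\end{proof}

\begin{lem}\label{lem:minsep}
Every minimal separator is a union of at most two fringes.
\end{lem}
\begin{proof}
Let $S$ have full components $L$ and $R$. Choose a connected set $Z\subseteq L$ of minimum cardinality with $S\subseteq\Nb(Z)$. If $|Z|\le3$, then $S=\Nb(Z)\cap\Nb(R)$ is a fringe. Otherwise $Z$ is a clique, by Lemma~\ref{lem:clique} applied to the sets $R+s$ $(s\in S)$.

Choose a two-element subset $A=\{a_1,a_2\}$ of $Z$, and let $P=Z\sm A$. By minimality there is a vertex $b_i\in S$ whose only neighbour in $Z$ is $a_i$, for $i=1,2$. Let $C=(\Nb(b_1)\cap\Nb(b_2))\sm\Nb[A]$. Then $S\cap\Nb(A)=\Nb(A)\cap\Nb(R)$ and $C\cap\Nb(P)$ are fringes. We will show that $S\sm\Nb(A)=C\cap\Nb(P)$.

Any $s\in S\sm\Nb(A)$ has a neighbour $z\in P$. If $sb_1\notin E$, then Lemma~\ref{lem:nested} is contradicted by $B=R$, the vertices $s,b_1$ and the sets $\{z,a_2\}$, $\{a_1,a_2\}$. So $s$ is adjacent to $b_1$, and likewise to $b_2$. Hence $s\in C\cap\Nb(P)$.

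Conversely, let $x\in C$ have a neighbour $z\in P$, and suppose that $x\notin S$. Then $P+x$ is a connected subset of $L$ which is smaller than $Z$, so some $s\in S$ has no neighbour in $P+x$. By symmetry, assume that $sa_1\in E$. Now Lemma~\ref{lem:nested} is contradicted by $B=\{z\}$, the vertices $a_1,x$ and the sets $R+s$, $R+b_2$.
\end{proof}

\subsection{Potential maximal cliques}

In the next three lemmas $\Omega$ is a PMC, and ``component'' means a component of $G-\Omega$. The first two adapt arguments from~\cite[Sec.\,4]{CPPT} to the class $\sE$.

\begin{lem}\label{lem:adhesion}
\begin{enumerate}[label=(\alph*)]
\item Every independent set $I\subseteq\Omega$ with $|I|\geq2$ lies in an adhesion.\label{ad:indep}
\item Let $x,y,y'\in\Omega$ be distinct, with $yy'\in E$ and $xy,xy'\notin E$. Suppose that a component $D$ is adjacent to $x$ and $y$ but not $y'$, and a component $D'$ is adjacent to $x$ and $y'$ but not $y$. Then any component is adjacent to $x$ if and only if it is adjacent to at least one of $y,y'$.\label{ad:edge}
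\end{enumerate}
\end{lem}
\begin{proof}
A minimal counterexample $I$ to \ref{ad:indep} has three distinct vertices $x_1,x_2,x_3$. For each $i$, some component $D_i$ is adjacent to all of $I-x_i$, and not to $x_i$. Joining the three vertices by shortest paths through $D_1,D_2,D_3$ gives a hole of length at least six.

In \ref{ad:edge}, shortest paths from $x$ to $y$ through $D$ and from $x$ to $y'$ through $D'$ form a long hole, which must have length five. A component violating the conclusion differs from $D$ and $D'$. It contains a vertex whose set of neighbours on the hole is $\{x\}$ or a nonempty subset of $\{y,y'\}$. This gives an extended $C_5$.
\end{proof}

\begin{lem}\label{lem:twocover}
If a component $D$ is adjacent to $x$, then $\Omega\subseteq\Nb[x]\cup\Nb(D)\cup\Nb(D')$ for some component $D'$.
\end{lem}
\begin{proof}
Otherwise there is a minimal set $Y\subseteq\Omega\sm(\Nb[x]\cup\Nb(D))$ such that $Y+x$ lies in no adhesion. It is nonempty, so it contains an edge $yy'$ by Lemma~\ref{lem:adhesion}\ref{ad:indep}. The adhesions containing $Y+x-y'$ and $Y+x-y$ give two components as in Lemma~\ref{lem:adhesion}\ref{ad:edge}. But $D$ is adjacent to $x$ and to neither of $y,y'$, a contradiction.
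\end{proof}

\begin{lem}\label{lem:dichotomy}
Let $L$ be a component. Then either $\Omega$ is the union of $\Nb(L)$ and one other adhesion, or $L$ is a component of $G-\Nb[A]$ for some set $A$ of at most three vertices.
\end{lem}
\begin{proof}
Let $S=\Nb(L)$ and $X=\Omega\sm S$, so $X\neq\es$. If $S\subseteq\Nb(A)$ for some $A\subseteq X$ with $|A|\le3$, the second alternative holds. So assume that any three or fewer vertices of $X$ have a common non-neighbour in $S$.

We first show that each $v\in X$ has a component $D_v$ with $\Omega\sm\Nb(v)\subseteq\Nb(D_v)$. If not, choose $Y\subseteq\Omega\sm\Nb[v]$ such that $Y+v$ lies in no adhesion, minimising first $|Y\cap X|$ and then $|Y|$. Since $v$ has a non-neighbour in $S$, it lies in an adhesion. So $Y\ne\es$, and $Y$ contains an edge $yy'$ by Lemma~\ref{lem:adhesion}\ref{ad:indep}. There are two cases.
\begin{enumerate}[label=(\roman*)]
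\item One of $y,y'$ lies in $S$. By the choice of $Y$, both $Y+v-y'$ and $Y+v-y$ lie in adhesions. So Lemma~\ref{lem:adhesion}\ref{ad:edge} applies to $v,y,y'$. But $L$ is adjacent to one of $y,y'$ and not to $v$.
\item Both $y$ and $y'$ lie in $X$. Let $s\in S$ be a common non-neighbour of $v,y,y'$. By the minimality of $|Y\cap X|$, both $Y+v+s-y'$ and $Y+v+s-y$ lie in adhesions, and these omit $y'$ and $y$ respectively. So Lemma~\ref{lem:adhesion}\ref{ad:edge} applies to $s,y,y'$. But $L$ is adjacent to $s$ and to neither of $y,y'$.
\end{enumerate}
Both cases are contradictory, so we may fix a component $D_v$ for each $v\in X$.

Choose $v$ to maximise $|\Nb(D_v)\cap X|$, and suppose that there is a vertex $u\in X\sm\Nb(D_v)$. Since $u\in\Nb(D_u)$, there is a vertex $y\in X\cap\Nb(D_v)$ with $y\notin\Nb(D_u)$. Then $uy\in E$. A common non-neighbour $s\in S$ of $u,v,y$ lies in both $\Nb(D_u)$ and $\Nb(D_v)$. So Lemma~\ref{lem:adhesion}\ref{ad:edge} applies to $s,u,y$, and $L$ again gives a contradiction. Hence $X\subseteq\Nb(D_v)$, and the first alternative holds.
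\end{proof}

The PMCs for which the second alternative always holds can be listed, using the vertex-by-vertex method of Bouchitt\'e and Todinca~\cite{BT2}.

\begin{thm}\label{thm:pmc}
We can compute in polynomial time a family $\Pi$ of subsets of $V$ such that every PMC of $G$ either belongs to $\Pi$ or is the union of two minimal separators.
\end{thm}
\begin{proof}
Let $\cY$ consist of the components of the graphs $G-\Nb[A]$ with $|A|\le3$. By Lemma~\ref{lem:dichotomy}, it suffices that $\Pi$ contains each PMC $\Omega$ for which all components of $G-\Omega$ lie in $\cY$.

Let $V_j=\{v_1,\ldots,v_j\}$, $G_j=G[V_j]$ and $\Omega_j=\Omega\cap V_j$. Let $i\geq0$ be least such that $\Omega_j$ is a PMC of $G_j$ for all $j\geq i$. The sets $\Omega_j$ and $\Omega_j+v_{j+1}$ cannot both be PMCs of $G_{j+1}$, since if the second is, then $v_{j+1}$ lies in a full component for the first. Hence $\Omega$ can be computed from $i$ and $\Omega_i$. So we need only list polynomially many candidates for $\Omega_i$.

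If $i=0$ then $\Omega_i=\es$. Otherwise $\Omega_{i-1}$ is not a PMC of $G_{i-1}$. For the rest of the proof, neighbourhoods are taken in $G_i$. If $\Omega_{i-1}$ has a full component in $G_{i-1}$, this lies in a component $D$ of $G_i-\Omega_i$. Since $D$ is not full, we have $\Omega_i=\Nb(D)+v_i$.

Otherwise some nonadjacent $x,y\in\Omega_{i-1}$ lie in no common adhesion in $G_{i-1}$. Then exactly one component $D$ of $G_i-\Omega_i$ is adjacent to both, namely the one containing $v_i$. So their common neighbours lie in $\Omega_i\cup D$. Applying Lemma~\ref{lem:twocover} in $G_i$ to $x$ and to $y$, we obtain components $D',D''$ with
\[ \Omega_i=\Nb(D)\cup\Nb(D')\cup\Nb(D'')\cup\bigl((\Nb(x)\cap\Nb(y))\sm D\bigr). \]
In either case $\Omega_i$ is determined by at most two vertices and three components of $G_i-\Omega_i$. Each of these is a component of $Y\cap V_i$ for some $Y\in\cY$, so there are polynomially many choices.
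\end{proof}

\subsection{Hulls}\label{sec:hulls}

Fix the family $\Pi$. We call a set \emph{simple} if it is a union of at most 18 sets, each of which is a fringe or a member of $\Pi$. By Lemma~\ref{lem:minsep} and Theorem~\ref{thm:pmc}, a union of four PMCs and a minimal separator is simple. We will expand the complements of simple sets in terms of polynomially many others, while retaining control of the boundaries of their components.

An \emph{anchor family} is a family $\cA$ of connected sets which is closed under taking connected supersets, and in which membership can be tested in polynomial time. Let $K$ be connected. A vertex $u\in\Nb(K)$ is \emph{loose} for $K$ if it has no neighbour in any member of $\cA$ that is anticomplete to $K$. This can be tested by examining the components of $G-\Nb[K]$. We say that $K$ is \emph{$\cA$-anchored} if it has no loose vertex, and that $U\subseteq V$ is \emph{$\cA$-closed} if all its components are $\cA$-anchored.

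\begin{lem}\label{lem:closed}
If $U\subseteq U'$ and $U'$ is $\cA$-closed, then $U'$ contains every vertex which is loose for a component of $U$. In particular, the intersection of two $\cA$-closed sets is $\cA$-closed.
\end{lem}
\begin{proof}
Let $K$ be a component of $U$, and let $K'$ be the component of $U'$ containing it. A vertex $u\in\Nb(K)\sm U'$ lies in $\Nb(K')$. So it has a neighbour in a member of $\cA$ which is anticomplete to $K'$, and hence to $K$. Thus $u$ is not loose for $K$. The second statement follows because $\Nb(K)\cap U=\es$.
\end{proof}

\begin{thm}\label{thm:hull}
Given an anchor family $\cA$, we can compute in polynomial time a family $\cB(\cA)$ of $\cA$-closed sets with the following property. For any $\cA$-closed set $U$ whose complement is simple, we can compute in polynomial time integers $c_H$ such that
\[ [U]=\sum_{H\in\cB(\cA):\ H\subseteq U}c_H\,[H]. \]
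\end{thm}
\begin{proof}
A \emph{scheme} $\sigma$ is a list of at most 18 items, each a frame or a member of $\Pi$. There are polynomially many schemes. Let $F$ be the union of the members of $\Pi$ listed in $\sigma$. Let $\cU_\sigma$ consist of the $\cA$-closed sets whose complement is the union of $F$ and one $\phi$-fringe for each frame $\phi$ in $\sigma$. By Lemmas~\ref{lem:fringe}\ref{fr:union} and~\ref{lem:closed}, the family $\cU_\sigma$ is closed under intersection. So any set $J$ which lies in a member of $\cU_\sigma$ lies in a least one, its \emph{hull} $h(J)$.

To compute the hull, start with $H=J$ and repeat the following. If $H$ meets $F$, report that there is no hull. Otherwise enlarge $H$ to $V\sm(F\cup\bigcup_\phi\phi(H))$. If some vertex is now loose for a component of $H$, add it to $H$, and if not, stop. By Lemmas~\ref{lem:fringe}\ref{fr:union} and~\ref{lem:closed}, the set $H$ stays inside every member of $\cU_\sigma$ containing $J$. There are at most $n+1$ rounds, and if we stop then $H\in\cU_\sigma$. This also tests membership in $\cU_\sigma$, whose members are their own hulls.

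Let $\cB_\sigma$ be the family of hulls of independent sets. If $J$ is independent and has a hull, it avoids $F$. By Lemma~\ref{lem:fringe}\ref{fr:top}, it then lies in exactly the same members of $\cU_\sigma$ as $\bigcup_\phi J_\phi$ does. So we can list $\cB_\sigma$ by computing the hulls of the independent sets with at most 18 vertices. Put $\cB(\cA)=\bigcup_\sigma\cB_\sigma$.

Given $U$, find a scheme with $U\in\cU_\sigma$. Define $c_H$ for the sets $H\in\cB_\sigma$ contained in $U$ by the unitriangular equations
\[ \sum_{H\in\cB_\sigma:\ H'\subseteq H\subseteq U}c_H=1\qquad(H'\in\cB_\sigma,\ H'\subseteq U), \]
and put $c_H=0$ otherwise. If $J\subseteq U$ is independent, then $H\in\cB_\sigma$ contains $J$ exactly when it contains $H'=h(J)$. So $\sum_Hc_H[H](J)=1$. If $J\nsubseteq U$, every term is zero.
\end{proof}

\section{Shattering a graph}\label{sec:shatter}

\subsection{Big and small sets}

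Fix a set $X\subseteq V$, which we wish to split. The \emph{mass} of $U\subseteq V$ is
\[ \gamma(U)=2^{n+1}|U\cap X|+\sum_{v_i\in U}2^i. \]
Distinct sets have distinct masses, and $\gamma(U)<\gamma(U')$ implies $|U\cap X|\leq|U'\cap X|$. Let $T$ be connected. A component $L$ of $G-\Nb[T]$ \emph{outweighs} $T$ if $\gamma(L)>\gamma(T^L)$. We call $T$ \emph{small} if some component outweighs it, and \emph{big} otherwise. This can be decided in polynomial time.

\begin{lem}\label{lem:big}
\begin{enumerate}[label=(\alph*)]
\item Any two big sets touch.\label{big:touch}
\item If $T$ is small, then $G-\Nb[T]$ has a big component.\label{big:side}
\item If $T$ is small, then $|T\cap X|\leq|X|/2$.\label{big:half}
\end{enumerate}
\end{lem}
\begin{proof}
\ref{big:touch} Let $T$ be big, and let $T_1$ be a connected set anticomplete to $T$. Let $L$ be the component of $G-\Nb[T]$ containing $T_1$. Since $T^L$ is anticomplete to $L$, it lies in a component $L_1$ of $G-\Nb[T_1]$. The set $T_1^{L_1}$ is anticomplete to $L_1\supseteq T$, so it lies in $L$. Hence
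$\gamma(L_1)\geq\gamma(T^L)>\gamma(L)\geq\gamma(T_1^{L_1})$, and $T_1$ is small.

\ref{big:side} Among the components which outweigh $T$, let $L$ have the largest mass. Suppose that a component $C$ of $G-\Nb[L]$ outweighs $L$. Then
\[ \gamma(C)>\gamma(L^C)\geq\gamma(L)>\gamma(T^L). \]
So $C\neq T^L$, and since $\Nb(C)\subseteq\Nb(L)\subseteq\Nb(T)$, the set $C$ is a component of $G-\Nb[T]$. If $\Nb(C)=\Nb(L)$, then $T^C=T^L$. Otherwise a vertex of $\Nb(L)\sm\Nb(C)$ joins $T$ to $L$, and $T^C=L^C$. In both cases $C$ outweighs $T$, contrary to the choice of $L$. So $L$ is big.

\ref{big:half} If $L$ outweighs $T$, then $|T\cap X|\leq|T^L\cap X|\leq|L\cap X|$, and $L$ is disjoint from $T$.
\end{proof}

Thus a connected set is big if and only if it touches every big set. In particular, the big sets form an anchor family. For small $T$, the big component in~\ref{big:side} is unique and contains every big set anticomplete to $T$. We denote it by $L(T)$.

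From now on, a \emph{face} is a set with no big subset, or equivalently one whose components are all small. A face is \emph{closed} if it is closed for the anchor family of big sets. This means that $\Nb(T)=\Nb(L(T))$ for each of its components $T$.

\begin{lem}\label{lem:facet}
The complement of a maximal face is a PMC.
\end{lem}
\begin{proof}
Let $M$ be a maximal face and $\Omega=V\sm M$. For each component $D$ of $M$, the big set $L(D)$ meets $\Omega$, so $D$ is not full. For each $u\in\Omega$, the component of $M+u$ containing $u$ is big. For nonadjacent $u,u'\in\Omega$ these two big sets touch, which is only possible if some component of $M$ is adjacent to both $u$ and $u'$.
\end{proof}

\subsection{Cancellation}\label{sec:cancel}

We now examine the coefficients $\mu(Q)$ of section~\ref{sec:mobius} for these faces.

\begin{lem}\label{lem:muclosed}
If $\mu(Q)\neq0$, then $Q$ is a closed face.
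\end{lem}
\begin{proof}
Let $T$ be a component of the face $Q$ and let $L=L(T)$. Suppose that $u\in\Nb(T)\sm\Nb(L)$, so that $u\in T^L$. By Lemma~\ref{lem:mobius}\ref{mob:cone}, there is a face $U\supseteq Q$ such that $U+u$ is not a face. Let $T'$ be the component of $U$ containing $T$. Any other component of $U$ avoids $\Nb(T)\supseteq\Nb(L)$, and so lies in $T^L$ if it is adjacent to $u$. Hence the component of $U+u$ containing $u$ lies in $T'\cup T^L$. This is anticomplete to the big set $L(T')\subseteq L$. So that component is small and $U+u$ is a face, a contradiction.
\end{proof}

The next theorem takes the place of the equation $Q=M_1\cap M_2$ in Prop.~\ref{prop:few}.

\begin{thm}\label{thm:cancel}
If $\mu(Q)\neq0$, then $V\sm Q$ is the union of four PMCs and at most one minimal separator. In particular, $V\sm Q$ is simple.
\end{thm}
\begin{proof}
Let $Q_0=Q$ and $R_0=V\sm Q$. For $i=1,\ldots,4$ in turn, choose a maximal face $M_i\supseteq Q_{i-1}$, and use Lemma~\ref{lem:mobius}\ref{mob:step} to choose $Y_i\subseteq R_{i-1}\sm M_i$ such that
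\[ \mu(Q_i;R_i)\neq0,\qquad\text{where } Q_i=Q_{i-1}\cup Y_i\text{ and }R_i=R_{i-1}\cap M_i. \]
Write $R=R_4$. The sets $Q,Y_1,\ldots,Y_4,R$ are pairwise disjoint. The set $V\sm Q$ is the union of $R$ and the four sets $V\sm M_i$, which are PMCs by Lemma~\ref{lem:facet}. So we may assume that $R\neq\es$, and it remains to find a minimal separator which contains $R$ and avoids $Q$.

By construction, $M_i$ contains $Q$, $R$ and each $Y_j$ with $j\neq i$. That is,
\begin{equation}\label{eq:drop}
 (Q_4\cup R)\sm Y_i\ \text{ is a face}\qquad(1\leq i\leq4).
\end{equation}
Let $u\in R$. By Lemma~\ref{lem:mobius}\ref{mob:cone}, there is a face $U$ with $Q_4\subseteq U\subseteq Q_4\cup R$ such that $U+u$ contains a big set. Let $Z_u$ be a minimal big subset of $U+u$. It contains $u$, and it meets all four sets $Y_i$ by~\eqref{eq:drop}. So it is a clique, by Lemma~\ref{lem:clique} applied to the family of big sets. Hence $Z_u\cap Q_4$ lies in a single component $T_u$ of $Q_4$, and $u\in\Nb(T_u)$.

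Both $T_u$ and $Z_u-u$ lie in one component $T'$ of $U$. The big set $L(T')\subseteq L(T_u)$ touches $Z_u$, and can do so only at $u$. Therefore
\begin{equation}\label{eq:insep}
 u\in\Nb(L(T_u)).
\end{equation}

We claim that $T_u$ does not depend on $u$. Suppose that $T_u\neq T_{u'}$, and write $Z=Z_u$ and $Z'=Z_{u'}$. Then $Z\cap Q_4$ is anticomplete to $Z'\cap Q_4$. Since $Z$ and $Z'$ are big, there are vertices $z\in Z$ and $z'\in Z'$ which are equal or adjacent, and at least one of them lies in $R$. So $\{z,z'\}$ meets at most one of the $Y_i$. Renumbering, which does not affect~\eqref{eq:drop}, assume that it avoids $Y_1,Y_2,Y_3$. As $Z$ and $Z'$ are cliques, the sets
\[ A_i=(Z\cup Z')\sm Y_i\quad(i=1,2,3),\qquad\qquad B=A_1\cap A_2\cap A_3 \]
are all connected. Each $A_i$ is small by~\eqref{eq:drop}, so let $L_i=L(A_i)$. This touches both $Z$ and $Z'$, but only at vertices of $Y_i$. Choose $x\in Z\cap Y_1$ touching $L_1$, and $x'\in Z'\cap Y_2$ touching $L_2$. They are nonadjacent vertices of $\Nb(B)$, with $x\in A_2\cap A_3$ and $x'\in A_1\cap A_3$. The sets $P=L_1\cup L_3$ and $P'=L_2\cup L_3$ are connected, because big sets touch, and they are anticomplete to $B$. This contradicts Lemma~\ref{lem:nested}, and proves the claim.

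So there is one component $T$ of $Q_4$ with $R\subseteq\Nb(L(T))$, by~\eqref{eq:insep}. The set $\Nb(L(T))$ is a minimal separator. It lies in $\Nb(T)$, so it avoids $Q_4\supseteq Q$.
\end{proof}

An independent set fails to be a face only if it contains a vertex $k$ for which $\{k\}$ is big. These \emph{big vertices} form a clique, and for each of them $V\sm\Nb[k]$ is a closed face. We call a set \emph{$X$-shattered} if it is a closed face, or is $V\sm\Nb(k)$ for a big vertex $k$. Thus each component $T$ of an $X$-shattered set is either a single vertex, or is small with $\Nb(T)=\Nb(L(T))$.

The only $X$-shattered set containing a big vertex $k$ is $V\sm\Nb(k)$. So the intersection of two distinct $X$-shattered sets is an intersection of two closed faces, and is again $X$-shattered by Lemma~\ref{lem:closed}.

\begin{cor}\label{cor:span}
Given $X$, we can compute in polynomial time a family $\cS(X)$ of $X$-shattered sets such that $[V]$ lies in the span of the functions $[U]$ $(U\in\cS(X))$.
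\end{cor}
\begin{proof}
An independent set contains at most one big vertex, so \eqref{eq:mobius} gives
\[ [V]=\sum_Q\mu(Q)[Q]+\sum_{k\text{ big}}\bigl([V\sm\Nb(k)]-[V\sm\Nb[k]]\bigr). \]
Let $\cA$ be the family of big sets. By Lemma~\ref{lem:muclosed} and Theorem~\ref{thm:cancel}, we may apply Theorem~\ref{thm:hull} to each $Q$ with $\mu(Q)\neq0$. The sets $H\subseteq Q$ in its expansion are closed faces. So let $\cS(X)$ consist of the faces in $\cB(\cA)$, together with $V\sm\Nb(k)$ and $V\sm\Nb[k]$ for each big vertex $k$.
\end{proof}

Note that the coefficients $\mu(Q)$ are never computed.

\section{Counting independent sets}\label{sec:counting}

\subsection{Controlling the boundary}

For $X\subseteq V$, let $\cA_X$ be the anchor family of all connected sets which meet $X$. We write \emph{$X$-anchored} for $\cA_X$-anchored. The size of $X$ will measure the complexity of the boundary of a set. As is usual in building tree decompositions, we keep it bounded by splitting it evenly. The following lemma shows that a split adds only one new vertex.

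\begin{lem}\label{lem:split}
Let $K$ be $X$-anchored and let $U$ be $X'$-shattered. Let $K'$ be a component of $K\cap U$ with $|K'|\geq2$, and let $T$ be the component of $U$ containing $K'$. Then $|T\cap X'|\leq|X'|/2$, and $K'$ is $((X\cap T)+\ell)$-anchored for any $\ell\in L(T)$.
\end{lem}
\begin{proof}
Here big and small sets are defined using $X'$. The set $T$ is small, with $\Nb(T)=\Nb(L(T))$, so the first statement is Lemma~\ref{lem:big}\ref{big:half}. Let $u\in\Nb(K')$. If $u\notin T$, then $u\in\Nb(T)$. So $u$ has a neighbour in $L(T)$, which contains $\ell$ and is anticomplete to $K'$.

If $u\in T$, then $u\notin K$, so $u\in\Nb(K)$. Hence $u$ has a neighbour in a connected set $P$ which is anticomplete to $K$ and contains some $x\in X$. If $x\in T$, then $P$ is the set we require. Otherwise $P+u$ meets both $T$ and its complement, so $P$ meets $\Nb(T)$. Then $P\cup L(T)$ is connected, contains $\ell$ and is anticomplete to $K'$.
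\end{proof}

The \emph{table} consists of all components of members of $\cB(\cA_X)$, for all $X$ with $|X|\leq3$. Each entry is stored with a set $X$ for which it arose, and so is $X$-anchored. By Theorem~\ref{thm:hull}, the table can be listed in polynomial time.

\begin{lem}\label{lem:lookup}
Let $K$ be $X$-anchored, where $|X|\le2$. If all table entries contained in $K$ have been evaluated, then $K$ can be evaluated in polynomial time.
\end{lem}
\begin{proof}
The set $\Nb(K)$ is the union of the sets $\Nb(L)$, for the components $L$ of $G-\Nb[K]$ which meet $X$. So it is a union of at most two minimal separators, and is simple by Lemma~\ref{lem:minsep}. Let $U=V\sm\Nb(K)$ and choose $k\in K$. Then $K$ is a component of $U$, and any other component $C$ is anticomplete to $K$ with $\Nb(C)\subseteq\Nb(K)$. Hence $U$ is $\cA_{X+k}$-closed. Multiplying the expansion of $[U]$ in Theorem~\ref{thm:hull} by $[K]$ gives
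\[ [K]=\sum_{H\in\cB(\cA_{X+k}):\ H\subseteq U}c_H\,[H\cap K]. \]
Since $H\subseteq U$, each component of $H\cap K$ is a component of $H$, and so is a table entry.
\end{proof}

\subsection{The algorithm}

The main procedure evaluates an $X$-anchored set $K$ by splitting a given set $X'$. The reason for each step is noted below it.

\medskip\noindent\texttt{SPLIT}$(K,X,X')$
\begin{enumerate}[label=(\arabic*)]
\item Compute $\cS(X')=\{U_1,\ldots,U_N\}$.\\[2pt]
$\bullet$ By Cor.~\ref{cor:span}, multiplied by $[K]$, the function $[K]$ lies in the span of the $[K\cap U_i]$.
\item For all $i,j$, evaluate each component $K'$ of $K\cap U_i\cap U_j$ as follows. If $|K'|=1$, do so directly. Otherwise let $T$ be the component of $U_i\cap U_j$ containing $K'$, choose $\ell\in L(T)$, and put $X''=(X\cap T)+\ell$. If $|X''|\leq2$, use Lemma~\ref{lem:lookup}. If not, call \texttt{SPLIT}$(K',X'',X'')$.\label{step:pieces}\\[2pt]
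$\bullet$ The set $U_i\cap U_j$ is $X'$-shattered, so $K'$ is $X''$-anchored by Lemma~\ref{lem:split}.
\item Solve the equations \eqref{eq:normal} for the sets $K\cap U_i$. Return $\nind(K)=\sum_ic_i\,\nind(K\cap U_i)$ and $W(K)=\sum_ic_iW(K\cap U_i)$.\\[2pt]
$\bullet$ All the data are products of values from step~\ref{step:pieces}, and Lemma~\ref{lem:squares} applies.
\end{enumerate}

\medskip\noindent\texttt{COUNT}
\begin{enumerate}[label=(\arabic*)]
\item List the table, and evaluate its single-vertex entries directly.
\item Take the other entries $K$ in order of increasing size. Call \texttt{SPLIT}$(K,X,X')$, where $X$ is the set stored with $K$, and $X'$ consists of any two vertices of $K$.\\[2pt]
$\bullet$ By Lemma~\ref{lem:split}, no set $K'$ in this call contains both vertices of $X'$. So every set passed to Lemma~\ref{lem:lookup}, here or in a nested call, is a proper subset of $K$. The table entries it contains have already been evaluated.
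\item Evaluate each component of $G$ by Lemma~\ref{lem:lookup}, and return the product.\\[2pt]
$\bullet$ A component of $G$ has no neighbours, so it is $\es$-anchored.
\end{enumerate}

\subsection{Running time analysis}

\begin{thm}\label{thm:main}
There is a deterministic polynomial time algorithm which, given a graph $G\in\sE$ with rational vertex weights, computes $W(V)$ exactly. In particular, independent sets can be counted in polynomial time in graphs without long holes, in $\sP_0$, and in $P_5$-free graphs.
\end{thm}
\begin{proof}
We have justified the steps of \texttt{COUNT}, so it remains to bound the time. A call to \texttt{SPLIT} made by \texttt{COUNT} has $|X|\leq3$, and so produces sets $X''$ with $|X''|\leq4$. A nested call has $X'=X$, so $|X''|\leq\lfloor|X|/2\rfloor+1$ by Lemma~\ref{lem:split}. Thus size 4 is reduced to at most 3, and size 3 to at most 2. Hence calls to \texttt{SPLIT} are nested at most three deep. The table has polynomial size, and each call has polynomially many subproblems, so there are polynomially many calls in total.

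Each value returned is exactly $\nind(K)\leq2^n$ or $W(K)$ for some $K\subseteq V$, and so has polynomially many bits. The equations \eqref{eq:normal} have integer coefficients of at most $n+1$ bits, so Gaussian elimination finds a solution in polynomial time. All other work is polynomial by Theorem~\ref{thm:hull}, Cor.~\ref{cor:span} and Lemma~\ref{lem:lookup}.
\end{proof}

\begin{rem}
The coefficients $c_i$ and $c_H$ do not depend on the weights. So the algorithm constructs a division-free arithmetic circuit of polynomial size, with rational constants, for the multivariate independence polynomial of $G$.
\end{rem}

\subsection{Consequences}

\begin{cor}\label{cor:sizes}
For $G\in\sE$, we can compute in polynomial time the total weight of the independent sets of each size. For nonnegative weights, we can also generate in expected polynomial time an independent set $J$ with probability exactly proportional to $\prod_{v\in J}w(v)$.
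\end{cor}
\begin{proof}
For the first statement, multiply all weights by $\lambda=0,1,\ldots,n$ in turn, and interpolate in $\lambda$. For the second, include a vertex $v$ in $J$ with probability $w(v)W(V\sm\Nb[v])/W(V)$. Then continue in $G-\Nb[v]$ if $v$ was included, and in $G-v$ if not. Both graphs are in $\sE$.
\end{proof}

This applies to the constraint satisfaction problems of Salamon and Jeavons~\cite{SalJ}, from which thick graphs arose. An instance with $\nu$ variables and binary constraints defines a graph with a clique of values for each variable, and an edge for each forbidden pair of values. Its solutions are the independent sets of size $\nu$. So the solutions can be counted in polynomial time whenever this graph has no long hole, whatever the treewidth of the constraint graph.

There can be no similar theorem for colourings unless $\textrm{FP}=\textrm{\#P}$, since counting these exactly is \#P-complete for cobipartite graphs~\cite{Thick}, which lie in $\sP_0$.

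We do not know whether Theorem~\ref{thm:main} holds for $P_6$-free graphs or, more generally, for graphs whose holes have bounded length. Lemma~\ref{lem:nested} fails for two vertices joined by many paths of length three, and the functions $[V\sm S]$ given by the minimal separators $S$ of that graph span a space of exponential dimension. So an extension to holes of length six would have to choose its separators more selectively.

\end{document}
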